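# A Polynomial Spectral Gap Theorem in Compact Simple Lie Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a dense subgroup of $SU(d)$, or of any compact simple Lie group, has a spectral gap once one non-amenable subgroup is algebraic, or merely Diophantine, in one representation of its closure. For algebraic generators we bound the gap polynomially in the degree and height of the entries. For almost every $k$-tuple we show that the gap up to frequency $r$ is at least $c(\log r)^{-A/k}$.

## §0. Introduction and Outline

Let $G\subset SU(d)$ be a compact connected Lie group with simple Lie algebra $\mathfrak g$. To $g_1,\dots,g_k\in G$ we attach the group $\Gamma$ that they generate and the measure
$$\mu=\frac1{2k}\sum_{i=1}^k(\delta_{g_i}+\delta_{g_i^{-1}}).\tag{0.1}$$
Convolution by $2k\mu$ is the Hecke operator. For a nontrivial irreducible representation $\pi$, let $|\pi|$ be the norm of its highest weight and $\gamma(\mu,\pi)$ the least eigenvalue of $1-\pi(\mu)$. Put
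$$\gamma_r(\mu)=\inf_{|\pi|\le r}\gamma(\mu,\pi),\qquad \gamma(\mu)=\gamma_\infty(\mu),\qquad \theta(\mu)=\gamma_{r_0}(\mu).$$
Here $r_0$, like the exponent $A$ below, is a large constant depending only on $G$. The Hecke operator has a *spectral gap* if $\gamma(\mu)>0$. The number $\theta(\mu)$ involves finitely many matrices, and is positive whenever $\Gamma$ is dense.

Bourgain and Gamburd [BG2] obtained a spectral gap for dense subgroups of $SU(d)$ with algebraic entries. Benoist and de Saxcé [BdS] extended this to all $G$.

Following [GJS], call a finitely generated matrix group *Diophantine* if, for some $\beta>0$, every element $w\ne1$ of word length at most $l$ satisfies $\|w-1\|\ge e^{-\beta l}$. Groups with algebraic entries are Diophantine.

**Theorem 1.** *Let $\Gamma$ be dense in $G$. Suppose there are a finitely generated subgroup $\Lambda\subset\Gamma$ and a continuous finite-dimensional representation $\tau$ of its closure such that $\tau(\Lambda)$ is Diophantine and not virtually solvable. Then $\gamma(\mu)>0$.*

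The theorems just quoted are the case where $\Lambda=\Gamma$ and $\tau(\Gamma)$ has algebraic entries. That the Diophantine property suffices was shown for free subgroups of $SU(2)$ in [BG1]; there all proper closed subgroups are virtually abelian. For larger groups, [BG2] and [BdS] use algebraicity again, through an effective Nullstellensatz. In §7 we apply Theorem 1 to groups in which every element other than $1$ has transcendental trace.

In the algebraic case we strengthen the conclusion.

**Theorem 2.** *Let $\Gamma$ be dense in $G$. Suppose the entries of $g_1,\dots,g_k$ lie in a number field $\mathbb K$ and have absolute logarithmic height at most $h$. Then*
$$\theta(\mu)\,\bigl(2k\,[\mathbb K:\mathbb Q]\,(h+1)\bigr)^{-A}\le\gamma(\mu)\le\theta(\mu).$$

The theorems of [BG2] and [BdS] give no bound in terms of these data. Varjú [V] asked whether $\gamma(\mu)\ge c\,\theta(\mu)$ always holds. He proved that $\gamma_r(\mu)\ge c\,\theta(\mu)(\log r)^{-a}$, with an exponent $a=a(G)\in(1,2]$. For typical generators we make the exponent tend to zero.

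**Theorem 3.** *Let $k\ge3$. For Haar almost every $(g_1,\dots,g_k)$ there is $c>0$ such that $\gamma_r(\mu)\ge c(\log r)^{-A/k}$ for all $r\ge r_0$.*

This improves on [V] when $k\ge A$. By [V, Lemma 5], words of length $O((\log\frac1\varepsilon)^{1+A/k})$ are then $\varepsilon$-dense in $G$. We do not settle whether all, or almost all, dense subgroups have a spectral gap.

The three results follow from one criterion. For a probability measure $\nu$ and a symmetric probability measure $\mu$, write
$$p(\nu,\rho)=\sup_{x\in G}\nu(B(x,\rho)),\qquad \mu_t=e^{-t}\sum_{j\ge0}\frac{t^j}{j!}\,\mu^{*j}.$$

**Theorem 4.** *Let $\mu$ be any symmetric Borel probability measure on $G$. Let $M\ge2$ and $r_0\le r\le\infty$. If*
$$p(\mu_{Mm},e^{-Mm})\le e^{-m}\quad\text{for all real } m \text{ with } M\le m\le\log r,\tag{0.2}$$
*then $\gamma_r(\mu)\ge\theta(\mu)M^{-A}$.*

The criterion in [BdS, Theorem 1.1] is qualitative, and asks for non-concentration near every proper closed subgroup. Theorem 4 asks for it only near points. In noncompact groups, which we do not treat, the passage from points to subgroups is singled out as an obstacle in [MY].

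We keep the scheme of [BG1, BG2]: escape, $L^2$-flattening, and high multiplicity in the sense of Sarnak and Xue. Two steps are different.

(a) *Growth.* The usual flattening lemma gains an unspecified amount that depends on the initial dimension of the measure. We show that a fixed number of convolutions roughly doubles this dimension, however small it is, provided one passes to a finer scale. Thus $O(\log M)$ rounds lead from dimension $1/M$ to a fixed dimension. This is the source of the polynomial bounds.

(b) *Escape.* If the walk concentrates near the stabilizer of a vector in a representation $V$, there is a concentrated almost invariant function on $V$. A tensor power of it has substantial mass on bases of $V$, and a basis has finite stabilizer. So the walk concentrates near points. No local fields or Nullstellensatz are needed.

Part I (§1–§4) is combinatorial and proves (a). Part II begins with the proof of Theorem 4 in §5, conditional on an escape statement $(*)$, which is verified in §6. Theorems 1 and 2 are deduced in §7, and Theorem 3 in §8.

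# Part I: Growth from a Single Scale

## §1. Notation and Conventions

Constants $c,C>0$ depend only on $G$ and may change from line to line. We fix an invariant inner product on $\mathfrak g$ and use the associated bi-invariant distance on $G$, with $|g|=\operatorname{dist}(g,1)$. Balls are open, $\operatorname{vol}$ is Haar probability measure, and $P_\delta=1_{B(1,\delta)}/\operatorname{vol}B(1,\delta)$.

Let $E=\operatorname{End}(\mathfrak g)$ with the Hilbert–Schmidt norm, and let $q=\dim E$. Concentration near affine hyperplanes is measured by
$$\omega(\nu,\rho)=\sup_{f,a}\ \nu\{g:|f(\operatorname{Ad}g)-a|\le\rho\},$$
where $f$ is a linear form of norm one on $E$ and $a\in\mathbb R$. Neither $p(\nu,\rho)$ nor $\omega(\nu,\rho)$ increases when $\nu$ is convolved, on either side, with a probability measure.

For a subset $Y$ of a ring, $\langle Y\rangle_s$ denotes the set of sums of at most $s$ terms $\pm y_1\cdots y_j$ with $y_i\in Y$ and $1\le j\le s$.

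A *$K$-approximate group* is an open set $H=H^{-1}\ni1$ such that $H^2$ is covered by $K$ left translates of $H$. Then $H^s$ is covered by $K^{s-1}$ such translates.

## §2. Sums and Products on the Line

Throughout, $J=2^j$ is a power of two. The point of the next statement is that the exponent of $N$ is quadratic in $J$, while that of $\delta$ is linear.

**Proposition 5.** *There is $s=s(J)$ with the following property. If $Y_0\subset\mathbb R$ is a $\delta$-separated set of $N\ge10$ points with diameter at most $1$, then $\langle Y_0\rangle_s$ contains $N^{J^2}$ points that are $\delta^{3J}N^{-11J^2}$-separated.*

**Proof.** We first use the halving argument of Guth, Katz and Zahl [GKZ]. Let $Y\subset\mathbb R$ have $n\ge2$ points, with minimal distance $\operatorname{gap}Y$. Let $Q$ be the set of quotients $(y_1-y_2)/(y_3-y_4)$ with $y_i\in Y$, $y_3\ne y_4$. It has at most $n^4$ elements and contains $0$ and $1$.

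Let $\eta\ge1/(2n^4)$ be the maximum of $\operatorname{dist}(\cdot,Q)$ on $[0,1]$. Write a point where it is attained as $(z+e)/2$, with $z\in[0,1]$ and $e\in\{0,1\}$. Choose $z'\in Q\cap[0,1]$ within $\eta$ of $z$. Then $(z'+e)/2$ is at distance at least $\eta/2\ge n^{-6}$ from $Q$. It equals $u/v$, where $u,v\in\langle Y\rangle_4$, $|u|\le|v|$ and $|v|\ge\operatorname{gap}Y$.

For distinct pairs $(x,y),(x',y')\in Y^2$ we have
$$|v(x-x')+u(y-y')|\ge|v|\,n^{-6}\operatorname{gap}Y.$$
This is clear if $y=y'$, and otherwise follows on factoring out $v(y-y')$. Hence $Y'=vY+uY$ has $n^2$ points, and
$$\operatorname{gap}Y'\ge n^{-6}(\operatorname{gap}Y)^2,\qquad \frac{\operatorname{diam}Y'}{\operatorname{gap}Y'}\le n^7\,\frac{\operatorname{diam}Y}{\operatorname{gap}Y}.\tag{2.1}$$

Put $x=\operatorname{gap}Y_0\in Y_0-Y_0$, so that $\delta\le x\le N^{-1/2}$. Applying the construction $j$ times to $Y_0$ gives a set $Y_j$ of $N^J$ points with
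$$\operatorname{gap}Y_j\ge\delta^JN^{-3J^2},\qquad \operatorname{diam}Y_j\le x^{-1}N^{7J}\operatorname{gap}Y_j.$$

Let $y$ be the first power of $x$ not exceeding $xN^{-7J}/10$. Its exponent is at most $14J+3$, and $y\ge\delta^2N^{-8J}$. Also $y\operatorname{diam}Y_j\le\frac1{10}\operatorname{gap}Y_j$. Looking at the first differing digit, we see that the $N^{J^2}$ sums
$$\sum_{i=0}^{J-1}y^iz_i\qquad(z_i\in Y_j)$$
are separated by $y^J\operatorname{gap}Y_j\ge\delta^{3J}N^{-11J^2}$. They all lie in $\langle Y_0\rangle_{s(J)}$. ∎

## §3. Approximate Groups

**Proposition 6.** *There is $C_1\ge1$, and for each $J$ there is $k_0(J)$, such that the following holds. Let $K\ge2$ and $\ell\ge m\ge k_0(J)\log K$. Let $H$ be a $K$-approximate group, and let $\nu$ be a probability measure with*
$$\nu(xH)\ge1/K\ \text{ for some }x,\qquad \omega(\nu,e^{-\ell})\le e^{-m}.$$
*Then $H$ contains at least $e^{J^2m/(8q)}$ points that are $4\delta$-separated, where*
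$$\delta=\exp\bigl(-C_1(J\ell+J^2m)\bigr).\tag{3.1}$$

**Proof.** Put $\rho=e^{-\ell}$. By the choice of $k_0$, it is as small as we wish in terms of $J$. The exponents $C$ below do not depend on $J$, while the integers $s,s'$ may.

Let $\sigma$ be the normalized restriction of $x^{-1}\nu$ to $H$. Then
$$\omega(\sigma,\rho)\le e^{-m/2}.\tag{3.2}$$

*Step 1: a basis.* Let $\mathcal A=\operatorname{Ad}H$. By (3.2) we can choose $b_1,\dots,b_q\in\mathcal A$, each at distance more than $\rho$ from the span of its predecessors. In orthonormal coordinates on $E$ we have $|\det(b_1,\dots,b_q)|\ge\rho^q$. Cramer's rule gives:

(3.3) A multilinear map of norm $a$ in boundedly many variables from $E$ takes a value of norm at least $\rho^Ca$ at some tuple of the $b_i$.

*Step 2: scalars.* We use a device from the theory of polynomial identities, in the manner of Razmyslov. The Capelli polynomial is multilinear and alternating in $x_1,\dots,x_q\in E$, so
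$$\sum_{\iota\in S_q}\operatorname{sgn}(\iota)\,y_0x_{\iota(1)}y_1\cdots x_{\iota(q)}y_q=\det(x_1,\dots,x_q)\,Z(y_0,\dots,y_q)\tag{3.4}$$
for a multilinear $E$-valued map $Z$. This map is nonzero. Indeed, let $x_i=e_{\alpha_i\beta_i}$ list the matrix units, and take $y_0=y_q=1$ and $y_i=e_{\beta_i\alpha_{i+1}}$ for $0<i<q$. After multiplying the left side by $e_{1\alpha_1}$ on the left and $e_{\beta_q1}$ on the right, only the identity permutation contributes, and it gives $e_{11}$.

By (3.3), fix $y_i\in\mathcal A$ so that $Z=Z(y_0,\dots,y_q)$ has norm at least $\rho^C$. The form $\lambda_0(x)=\det(x,b_2,\dots,b_q)$ also has norm at least $\rho^C$.

Since $E$ is a full matrix algebra, the trilinear form $\lambda_0(u_1Zu_2Zu_3)$ in $u_1,u_2,u_3$ is nonzero whenever $\lambda_0$ and $Z$ are. By compactness its norm is at least $c\|\lambda_0\|\|Z\|^2$. Fix $u_i\in\mathcal A$ so that its value $\alpha$ satisfies $|\alpha|\ge\rho^C$, and put $\lambda=\alpha\lambda_0$. Then $\rho^C\le\|\lambda\|\le C$, and
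$$\lambda(x)\lambda(x')=\lambda\bigl(u_1\cdot\lambda_0(x)Z\cdot u_2\cdot\lambda_0(x')Z\cdot u_3\bigr).$$
By (3.4), $\lambda_0(x)Z$ is a fixed integer polynomial in $x$ and elements of $\mathcal A$. Hence for each $s'$ there is $s$, depending only on $s'$ and $q$, with
$$\langle\lambda(\mathcal A)\rangle_{s'}\subset\lambda(\langle\mathcal A\rangle_s).$$

By (3.2), the bounded set $\lambda(\mathcal A)$ contains $e^{m/2}$ points that are $\rho\|\lambda\|$-separated. Choose $\lceil e^{m/4}\rceil$ of them in an interval of length one, apply Proposition 5, and lift the resulting points to $E$. We obtain:

(3.5) There is a set $S\subset\langle\mathcal A\rangle_s$ of at least $e^{J^2m/4}$ points, separated by $\exp(-C(J\ell+J^2m))$.

*Step 3: small elements.* We claim:

(3.6) For every $0<r\le\rho^2$ there is $\zeta\in H^2$ with $\rho^2r\le|\zeta|\le r$.

The argument is related to the use of Jordan's method in [BrG]. Fix $r_1=r_1(G)$ below the injectivity radius, so small that $\exp$ is $2$-bi-Lipschitz on the closed ball of radius $r_1$.

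Cover $G$ by $C$ balls of diameter at most $r_1$. One has $\sigma$-mass greater than $e^{-m/2}$. By (3.2), it contains $h,h'\in H$ with $\|\operatorname{Ad}h-\operatorname{Ad}h'\|>\rho$. Thus $\rho^2\le|h^{-1}h'|\le r_1$.

Now let $\zeta=\exp X\in H^2$ with $0<|X|\le r_1$. Its conjugates by elements of $H$ lie in $H^4$, at distance $|X|$ from $1$. They are covered by $CK^3$ open sets, each of diameter at most $|X|/2$ and contained in one left translate of $H$. For one of these sets, the $h$ for which it contains $h\zeta h^{-1}$ have $\sigma$-mass greater than $e^{-m/2}$.

Apply (3.2) to the form $a\mapsto\langle aX,X\rangle/|X|^2$. It gives two such elements $h,h'$ with $|\operatorname{Ad}(h)X-\operatorname{Ad}(h')X|>\rho|X|$. Therefore
$$\zeta'=(h\zeta h^{-1})^{-1}(h'\zeta h'^{-1})\in H^2,\qquad \rho^2|\zeta|\le|\zeta'|\le|\zeta|/2.$$
We can repeat this indefinitely without leaving $H^2$, which proves (3.6).

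*Step 4: back to the group.* This is the linearization used in [BG2, Corollary 10]. Apply (3.3) to the maps $b\mapsto(a-a')bX$. By (3.5), there is $\delta_1=\exp(-C(J\ell+J^2m))\le\rho^3$ such that
$$\max_i|(a-a')b_iX|\ge2\delta_1|X|\qquad(a\ne a'\in S,\ X\in\mathfrak g).$$

By (3.6), choose $\zeta=\exp X\in H^2$ with $\rho^2\delta_1^2\le|X|\le\delta_1^2$. Let $T_i$ be a maximal $\delta_1|X|$-separated subset of $Sb_iX$. Taking nearest points injects $S$ into $\prod_i T_i$, so some $T_i$ has at least $e^{J^2m/(4q)}$ points.

Each $Y\in T_i$ is a sum of at most $s$ terms $\pm\operatorname{Ad}(h)X$ with $h\in H^{s+1}$. The product of the corresponding elements $h\zeta^{\pm1}h^{-1}$ lies in $H^{s'}$, and is within $O_J(|X|^2)$ of $\exp Y$. These products are therefore separated by $\delta_1|X|/4\ge4\delta_1^4$.

Some translate of $H$ contains at least $K^{-s'}e^{J^2m/(4q)}\ge e^{J^2m/(8q)}$ of them. Take $\delta=\delta_1^4$. ∎

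## §4. Flattening

We use Tao's noncommutative Balog–Szemerédi–Gowers theorem [T, Theorem 5.4], in the following form.

(4.1) *Let $K\ge2$, and let $U\subset G$ be a nonempty open set with $\|1_U*1_U\|_2^2\ge K^{-1}(\operatorname{vol}U)^3$. Then there are a $K^C$-approximate group $H$ and $x\in G$ with $\operatorname{vol}H\le K^C\operatorname{vol}U$ and $\operatorname{vol}(U\cap xH)\ge K^{-C}\operatorname{vol}U$.*

**Proposition 7.** *For each $J$ there are $n=n(J)$ and $m(J)$ such that, if $\ell\ge m\ge m(J)$ and $\omega(\nu,e^{-\ell})\le e^{-m}$, then*
$$p(\nu^{*n},\delta)\le e^{-J^2m/(30q)},$$
*with $\delta$ as in (3.1).*

**Proof.** Let $v=\operatorname{vol}B(1,\delta)$, $f_0=\nu*P_\delta$ and $f_{i+1}=f_i*f_i$. Each $f=f_i$ has the form $\nu'*P_\delta$ for a probability measure $\nu'$. So $f$ is lower semicontinuous, and $\Theta=\|f\|_2^2\le1/v$. Also $\omega(f,e^{-\ell})\le e^{-m}$.

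Put $K=e^{\varepsilon m}$, with $\varepsilon=\varepsilon(J)$ small. We claim that
$$\|f*f\|_2\le\|f\|_2/K\qquad\text{or}\qquad \Theta v\le e^{-J^2m/(10q)}.\tag{4.2}$$

Suppose the first alternative fails. The part of $f$ where $f>10K\Theta$ has $L^1$-norm at most $1/(10K)$. The part outside $U=\{f>\Theta/(10K)^2\}$ has $L^2$-norm at most $\sqrt\Theta/(10K)$. By Young's inequality, the remaining part $f'\le10K\Theta\,1_U$ satisfies $\|f'*f'\|_2\ge\sqrt\Theta/(2K)$. Hence
$$(\operatorname{vol}U)^3\ge\|1_U*1_U\|_2^2\ge K^{-C}\Theta^{-3},\qquad \operatorname{vol}U\le(10K)^2/\Theta.$$
By (4.1), there is a $K^C$-approximate group $H$ with
$$\operatorname{vol}H\le K^C/\Theta,\qquad \int_{xH}f\ge K^{-C}.$$

Since $f=\nu'*P_\delta$, some ball of radius $\delta$ meets $xH$ in volume at least $K^{-C}v$. Thus $\operatorname{vol}(H^2\cap B(1,2\delta))\ge K^{-C}v$. Translate this set by the $4\delta$-separated points supplied by Proposition 6. The translates are disjoint, so
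$$e^{J^2m/(8q)}K^{-C}v\le\operatorname{vol}H^3\le K^C/\Theta.$$
For $\varepsilon$ small, this proves (4.2).

The norms $\|f_i\|_2$ do not increase, so the second alternative holds at $I=\lceil J^2/\varepsilon\rceil$. Put $n=2^I$. By bi-invariance of the distance and Cauchy–Schwarz,
$$\nu^{*n}(B(x,\delta))\le\int_{B(x,(n+1)\delta)}f_I\le O_J\bigl(e^{-J^2m/(20q)}\bigr).$$
This suffices for $m\ge m(J)$. ∎

# Part II: Random Walks on $G$

## §5. Expansion in $G$

Let $\mu$ be symmetric. We may assume $\theta=\theta(\mu)>0$. As $\theta\le2$, the semigroup
$$\nu_t=\mu_{2t/\theta}$$
runs at least as fast as $\mu_t$. It satisfies $\|\pi(\nu_t)\|\le e^{-t}$ for all nontrivial irreducible $\pi$ with $|\pi|\le r_0$.

Let $m_0$ be a large constant. Call a triple $(t,\ell,m)$ *admissible* if
$$t,\ell\ge m\ge m_0,\qquad p(\nu_t,e^{-\ell})\le e^{-m}.$$

**Assumption $(*)$.** *There is $C_2\ge1$ such that every admissible triple satisfies*
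$$\omega(\nu_{qt},e^{-C_2\ell})\le e^{-m/C_2}.$$

In §6 we prove this for all sufficiently large $m_0$ and $r_0$. Neither $C_2$ nor the required size of $m_0$ depends on $r_0$.

We also need the flattening lemma of Benoist and de Saxcé [BdS, Lemma 2.5], which rests on de Saxcé's product theorem. We use it only with fixed parameters.

(5.1) *For $\kappa>0$ there is $\varepsilon>0$ such that the following holds for all small $\delta$. Let $\eta$ be a symmetric probability measure with $\|\eta*P_\delta\|_2^2\ge\delta^{-1/2}$. Suppose that, for all $\rho\ge\delta$, the $\rho$-neighborhood of every proper closed connected subgroup has $\eta*\eta$-measure at most $\delta^{-\varepsilon}\rho^\kappa$. Then $\|(\eta*P_\delta)^{*2}\|_2\le\delta^\varepsilon\|\eta*P_\delta\|_2$.*

**Proposition 8.** *There is $A_2$ such that, if $(t,\ell,m)$ is admissible and $\log|\pi|\ge m(2\ell/m)^{A_2}$, then*
$$\gamma(\mu,\pi)\ge\theta\,\frac mt\Bigl(\frac m{\log|\pi|}\Bigr)^{A_2}.$$

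**Proof.** Fix $J$ so large that $\xi=J^2/(30qC_2)$ is at least $2C_1C_2J$. Take $m_0\ge C_2m(J)$, and put
$$T=\max(\xi,\,q\,n(J)),\qquad C_3=30qC_1,\qquad u=\ell/m.$$
By $(*)$ and Proposition 7,
$$(t,\,um,\,m)\text{ admissible}\ \Longrightarrow\ \bigl(Tt,\ (u/2+C_3)\,\xi m,\ \xi m\bigr)\text{ admissible}.\tag{5.2}$$
After $i$ steps the ratio of the last two entries is at most $2^{-i}u+2C_3$. So if $2^i\ge u$, the triple $(T^it,3C_3\xi^im,\xi^im)$ is admissible.

Given $L$, take the largest $i$ with $3C_2C_3\xi^im\le L$, and apply $(*)$ again. With $\kappa=1/(3\xi C_2^2C_3)$ and $A_1$ large, we get
$$\omega(\nu_s,e^{-L})\le e^{-\kappa L}\quad\text{whenever }L\ge m(2u)^{A_1},\ \ s\ge t(L/m)^{A_1}.\tag{5.3}$$

Let $\varepsilon$ correspond to $\kappa$ in (5.1). Choose $\delta=c/|\pi|$ so that $\|\pi(P_\delta)-1\|\le\frac12$. Put $L=\log(1/\delta)$ and $s=t(L/m)^{A_1}$. If $A_2$ is large, then $\delta$ is small and $\varepsilon L/2\ge m(2u)^{A_1}$.

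We check the subgroup condition in (5.1) for $\eta=\nu_{s'}$, $s'\ge s$. It is trivial for $\rho\ge\delta^\varepsilon$, so let $\delta\le\rho<\delta^\varepsilon$. A proper closed connected subgroup preserves a nonzero proper subspace of $\mathfrak g$. Hence $\langle\operatorname{Ad}(g)X,Y\rangle$ vanishes on it for some unit vectors $X,Y$. By (5.3), its $\rho$-neighborhood has measure at most
$$\omega(\nu_s,C\rho)\le(C\rho)^\kappa\le\delta^{-\varepsilon}\rho^\kappa.$$

The function $P_\delta$ is central and $P_\delta\le CP_\delta*P_\delta$. So boundedly many applications of (5.1) give
$$\|\nu_{Cs}*P_\delta\|_2^2\le\delta^{-1/2}.$$
Weyl's formula gives $\dim\pi\ge c|\pi|$. Parseval's identity therefore yields
$$e^{-2Cs\gamma(\mu,\pi)/\theta}=\|\pi(\nu_{Cs})\|\le C\delta^{1/4}\le e^{-L/5}.$$
Thus $\gamma(\mu,\pi)\ge c\theta L/s$. Since $\log|\pi|\ge2m$, the constants can be absorbed into $A_2$. ∎

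**Proof of Theorem 4.** By the Peter–Weyl theorem, fix $\ell_0\ge m_0$ and a real finite sum $F$ of matrix coefficients such that
$$F\ge1_{B(1,e^{-\ell_0})},\qquad \int F\le e^{-m_0}/2.$$
Now fix $r_0$, large enough for §6, larger than the frequencies of $F$, and such that $\log r_0\ge m_0(2\ell_0/m_0)^{A_2}$.

The $\nu_t$-integral of any translate of $F$ differs from $\int F$ by at most $Ce^{-t}$. So $(t_0,\ell_0,m_0)$ is admissible for some $t_0=t_0(G)$. Proposition 8 gives a bound of the kind proved in [V]:
$$\gamma(\mu,\pi)\ge c\,\theta\,(\log|\pi|)^{-A_2}\qquad(|\pi|>r_0).\tag{5.4}$$

Increasing $M$ preserves (0.2), so we may assume $M\ge m_0$. The case $|\pi|\le r_0$ is trivial. Let $r_0<|\pi|\le r$, and put $m=(2M)^{-A_2}\log|\pi|$.

If $m\ge M$, then $(Mm,Mm,m)$ is admissible, and Proposition 8 gives $\gamma(\mu,\pi)\ge\theta M^{-1}(2M)^{-A_2^2}$. If $m<M$, then $\log|\pi|\le(2M)^{A_2+1}$ and we use (5.4). In both cases $\gamma(\mu,\pi)\ge\theta M^{-A}$. ∎

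## §6. Verification of Assumption $(*)$

In any unitary representation of $G$, put
$$\mathcal E_\mu(\psi)=\langle(1-\mu)\psi,\psi\rangle=\tfrac12\int\|g\psi-\psi\|^2\,d\mu(g).$$
If $\psi_0$ is a unit vector, then $\log\|\mu_t\psi_0\|$ is convex in $t$, by the spectral theorem. Comparing its derivative with the slope of a chord gives
$$\|\mu_t\psi_0\|=e^{-b},\quad\varphi=e^b\mu_t\psi_0\quad\Longrightarrow\quad\mathcal E_\mu(\varphi)\le b/t.\tag{6.1}$$
Jensen's inequality gives
$$\langle\mu_t\Phi,\Phi\rangle\ge\|\Phi\|^2\exp\bigl(-t\,\mathcal E_\mu(\Phi)/\|\Phi\|^2\bigr).\tag{6.2}$$
Both statements hold equally for $\nu_t$ and $\mathcal E=(2/\theta)\mathcal E_\mu$.

Let $G$ act on $E'=\mathbb R\oplus E$, trivially on $\mathbb R$ and by left multiplication through $\operatorname{Ad}$ on $E$. Fix an orthogonal decomposition of $\operatorname{End}(E')$ into real irreducible summands $V$. We require that $|\pi|\le r_0$ for all $\pi$ occurring in the spaces $V\otimes V$.

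For the rest of this section, $(t,\ell,m)$ is admissible and $\rho=e^{-\ell}$.

**Lemma 6.3.** *For each nontrivial summand $V$ and all unit vectors $v,v'\in V$,*
$$\nu_t\{g:|gv-v'|\le\rho\}\le Ce^{-cm}.$$

**Proof.** Let $n=\dim V$. For $y\in V$, let $\psi_y\in L^2(V)$ be the indicator of $B(y,2\rho)$, normalized to have norm one. Write $\|\nu_t\psi_v\|=e^{-b}$ and $\varphi=e^b\nu_t\psi_v$. Restricting $\nu_t\psi_v$ to $B(v',\rho)$ shows that the measure in question is at most $Ce^{-b}$.

We may therefore assume $b\le c_0m$, for a small constant $c_0$. By (6.1), $\mathcal E(\varphi)\le b/t\le c_0$.

The function $\varphi$ is supported in $\frac12\le|x|\le2$. Its matrix of second moments,
$$\Sigma=\int x\otimes x\ \varphi(x)^2dx,$$
satisfies $\|g\Sigma-\Sigma\|\le8\|g\varphi-\varphi\|$. Hence $\mathcal E(\Sigma)\le64c_0$. By our requirement on $r_0$, $\Sigma$ is within $8\sqrt{c_0}$ of its $G$-invariant part. That part is symmetric, hence scalar by irreducibility, and its trace is at least $\frac14$. For $c_0$ small we conclude that
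$$\int_{V^n}\det(x_1,\dots,x_n)^2\prod_i\varphi(x_i)^2\,dx=n!\det\Sigma\ge c.$$

The determinant is bounded on the support. So for a small constant $c_1$, the set $\Omega=\{|\det|\ge c_1\}\subset V^n$ and the function $\Phi=1_\Omega\,\varphi^{\otimes n}$ satisfy $\|\Phi\|\ge c$. The set $\Omega$ is invariant under the diagonal action. Therefore
$$\mathcal E(\Phi)\le\mathcal E(\varphi^{\otimes n})\le n^2b/t,$$
and (6.2) gives
$$\langle\nu_t\Phi,\Phi\rangle\ge ce^{-Cb}.\tag{6.4}$$

On the other hand, $e^{-nb}\Phi$ is an average of functions $\Psi_y=1_\Omega\,\psi_{y_1}\otimes\dots\otimes\psi_{y_n}$, with $|y_i|=1$. Each has norm at most one. Fix $y,y'$. If $\langle g\Psi_y,\Psi_{y'}\rangle\ne0$, there is $x\in\Omega$ with
$$|x_i-y_i|<2\rho,\qquad |gx_i-y_i'|<2\rho\qquad(1\le i\le n).$$
Any other $g'$ with $\langle g'\Psi_y,\Psi_{y'}\rangle\ne0$ then satisfies $|gx_i-g'x_i|\le8\rho$ for all $i$. Since $x\in\Omega$, the operators $g$ and $g'$ on $V$ differ by at most $C\rho$.

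As $\mathfrak g$ is simple, $G\to GL(V)$ is an immersion with finite kernel. So all such $g$ lie in $C$ balls of radius $\rho$. It follows that
$$\langle\nu_t\Phi,\Phi\rangle\le Ce^{2nb}p(\nu_t,\rho)\le Ce^{2nb-m}.$$
Together with (6.4), this gives $b\ge cm-C$. ∎

**Proof of $(*)$.** We use the familiar reduction of dimension by intersecting translates. Put $\hat g=(1,\operatorname{Ad}g)$. These vectors span $E'$, because $\operatorname{Ad}$ is nontrivial and absolutely irreducible. For $0\le j\le q$, let $\delta_j=\rho^{2j+2}$ and
$$a_j=\sup_{\dim F=j}\nu_{jt}\{g:\operatorname{dist}(\hat g,F)\le\delta_j\},$$
where $F$ ranges over linear subspaces of $E'$. Then $a_0=0$ and $\omega(\nu_{qt},\delta_q)\le a_q$.

Let $j\ge1$. We need only consider subspaces $F$ within $\delta_j$ of some $\hat g$. A proper invariant subspace contains no $\hat g$. So, by compactness, the orthogonal projection $\Pi_F\in\operatorname{End}(E')$ has a component of norm at least $c$ in some nontrivial summand $V$.

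Let $g,g'$ be independent with law $\nu_t$, and put $F_1=g^{-1}F$, $F_2=g'^{-1}F$. By Lemma 6.3, outside an event of probability $Ce^{-cm}$,
$$\|\Pi_{F_1}-\Pi_{F_2}\|\ge c\rho.$$
In that case, as the dimensions are equal, $(1-\Pi_{F_2})|_{F_1}$ has a singular value at least $c\rho$. Let $e\in F_1$ be the corresponding singular vector. Every point within $\delta_j$ of both $F_1$ and $F_2$ is within $C\delta_j/\rho\le\delta_{j-1}$ of $F_1\cap e^\perp$.

Take a further independent element $h$ with law $\nu_{(j-1)t}$. By Cauchy–Schwarz,
$$\mathbb P\bigl(\operatorname{dist}(g\hat h,F)\le\delta_j\bigr)^2\le\mathbb P\bigl(\operatorname{dist}(\hat h,F_i)\le\delta_j\text{ for }i=1,2\bigr)\le Ce^{-cm}+a_{j-1}.$$
Thus $a_j^2\le Ce^{-cm}+a_{j-1}$. It follows that $a_q\le e^{-m/C_2}$ for $C_2\ge2q+2$ and $m_0$ large. This proves $(*)$ and completes the proof of Theorem 4. ∎

## §7. Diophantine Subgroups

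The next lemma is a version at scale $\rho$ of the comparison of return probabilities due to Pittet and Saloff-Coste. Its first step is an inequality of Donsker–Varadhan type.

**Lemma 7.1.** *Let $\sigma^1,\dots,\sigma^n$ be symmetric probability measures with $\mathcal E_{\sigma^i}\le B\,\mathcal E_\mu$ on $L^2(G)$. Let $\eta=\sigma^1_{t_1}*\dots*\sigma^n_{t_n}$ and $t=\sum t_i>0$. Then*
$$p(\mu_{Bt},\rho)^3\le C\,p(\eta,\rho).$$

**Proof.** Let $\varphi\ge0$ be bounded, with $\|\varphi\|_2=1$. Let $u$ be bounded above and below by positive constants. For symmetric $\sigma$, put $u_s=\sigma_su$. Symmetrizing in $x$ and $gx$, and using the inequality of arithmetic and geometric means, we get
$$\frac d{ds}\int\varphi^2\log u_s=\iint\varphi(x)^2\,\frac{u_s(gx)}{u_s(x)}\,d\sigma(g)\,dx-1\ge-\mathcal E_\sigma(\varphi).$$
Apply this to the $n$ factors of $\eta$ in turn, and then use Jensen's inequality:
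$$\int\varphi^2\,\frac{\eta u}u\ge e^{-Bt\,\mathcal E_\mu(\varphi)}.$$
Taking $u=\varphi+\varepsilon$ and letting $\varepsilon\to0$ gives
$$\langle\eta\varphi,\varphi\rangle\ge e^{-Bt\,\mathcal E_\mu(\varphi)}.\tag{7.2}$$

Now let $\psi_0$ be the $L^2$-normalized indicator of $B(1,2\rho)$. Write $\|\mu_{Bt}\psi_0\|=e^{-b}$ and $\varphi=e^b\mu_{Bt}\psi_0$. As in Lemma 6.3, $p(\mu_{Bt},\rho)\le Ce^{-b}$.

By (6.1) and (7.2), $\langle\eta\varphi,\varphi\rangle\ge e^{-b}$. Since $e^{-b}\varphi$ is an average of translates of $\psi_0$, we also have
$$\langle\eta\varphi,\varphi\rangle\le e^{2b}p(\eta,4\rho)\le Ce^{2b}p(\eta,\rho).$$
Hence $e^{-3b}\le Cp(\eta,\rho)$. ∎

If $\mu$ is as in (0.1), the hypothesis $\mathcal E_\sigma\le B\mathcal E_\mu$ holds, for some $B$, for every finitely supported symmetric $\sigma$ on $\Gamma$. This follows from the triangle inequality.

**Proof of Theorem 1.** Let $\sigma$ be the measure (0.1) attached to generators of $\Lambda$. The group $\tau(\Lambda)$ is non-amenable, by the Tits alternative. By Kesten's theorem there is $\kappa_0>0$ with $\mathcal E_\sigma(f)\ge\kappa_0\|f\|^2$ on $\ell^2(\tau(\Lambda))$. So each fiber of $\tau$ has $\sigma_t$-mass at most $e^{-\kappa_0t}$.

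A continuous representation of a closed subgroup is smooth. Hence $\|\tau(w)-1\|\le C_\tau|w|$ for $w\in\overline\Lambda$. Let $\beta$ be the Diophantine constant. Once $e^{\beta t}>2C_\tau$, two words of length at most $3t$ in one ball of radius $e^{-7\beta t}$ must have the same image under $\tau$. A Poisson variable of mean $t$ exceeds $3t$ with probability at most $e^{-t}$. Therefore
$$p(\sigma_t,e^{-7\beta t})\le e^{-t}+e^{-\kappa_0t}.\tag{7.3}$$

By Lemma 7.1, $\mu$ satisfies (0.2) with $r=\infty$ for some $M$. Since $\theta(\mu)>0$, Theorem 4 applies. ∎

**Proof of Theorem 2.** The upper bound is trivial. For the lower bound, we track the constants in (7.3), with $\sigma=\mu$ and $\tau$ the inclusion in $SU(d)$.

For a place $v$ of $\mathbb K$, let $S_v$ be the maximum of $1$ and the $v$-absolute values of the entries of the $g_i$. For a word $w$ of length at most $l$, the entries of $w-1$ are bounded at $v$ by $(C_vS_v^d)^l$. Here $C_v\le C$, and $C_v=1$ at finite places. So these entries have height at most $Ck(h+1)l$. By Liouville's inequality we may take
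$$\beta=Ck\,[\mathbb K:\mathbb Q]\,(h+1).$$

Breuillard's strong Tits alternative [Br] gives $N=N(d)$ with the following property. If a finite symmetric set containing $1$ generates a subgroup of $GL_d(\mathbb C)$ that is not virtually solvable, then two words of length at most $N$ in it freely generate a free group.

Every unit vector in $\ell^2(\Gamma)$ is moved a distance at least $c$ by one of these two words. It is thus moved at least $c/N$ by some $g_i$, and so $\kappa_0\ge c/k$. Now (7.3) gives (0.2) with $M=Ck\beta$ and $r=\infty$. Apply Theorem 4. ∎

**Example.** Let $a,b\in SU(2)$ be free generators with algebraic entries. In $G=SU(4)$ take
$$g_1=a\oplus a',\qquad g_2=b\oplus b',\qquad g_3,$$
where $a',b'\in SU(2)$ and $g_3\in SU(4)$ are Haar random.

The group $\Gamma$ is almost surely dense. Indeed, $g_3$ topologically generates a random maximal torus. That torus lies in finitely many proper closed subgroups, and each meets the conjugacy class of $g_1$ in a null set. Theorem 1 applies, with $\Lambda=\langle g_1,g_2\rangle$ and $\tau$ the upper left block.

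Yet almost surely every element of $\Gamma$ other than $1$ has transcendental trace. By analyticity, it suffices to see that the trace of a nontrivial cyclically reduced word is a non-constant function of $(a',b',g_3)$.

For a word in $g_1,g_2$, compare $(a',b')=(1,1)$ with $(a',b')=(a,b)$. If $g_3^{\pm1}$ occurs $n\ge1$ times, put $g_3=u\operatorname{diag}(z,1,1,z^{-1})u^{-1}$. The coefficient of $z^n$ in the trace is a product of entries of matrices $u^{-1}xu$ with $x\in\Lambda$. Off-diagonal entries occur only for non-scalar $x$. So this coefficient is nonzero for generic $u$.

## §8. Random Generators

For almost every pair in $SO(3)$, Kaloshin and Rodnianski [KR] showed that words of length $m$ are $e^{-O(m^2)}$-separated. We need separation only with high probability. In that form, each further generator lowers the exponent.

**Lemma 8.1.** *There is $m_1$ with the following property. Let $\sigma$ be symmetric, with $\omega(\sigma_t,e^{-\ell})\le e^{-m}$ and $\ell\ge m\ge m_1$. For $n\ge1$, put*
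$$\eta_g=(\sigma_t*g\sigma_tg^{-1})^{*n},\qquad \delta=e^{-Cn(\ell+mn)}.$$
*Then $\int_Gp(\eta_g,\delta)^2\,dg\le e^{-mn/2}$.*

**Proof.** We have $p(\eta_g,\delta)^2\le\mathbb P(|w'^{-1}w|\le2\delta)$, for independent $w,w'$ with law $\eta_g$. Moreover
$$w'^{-1}w=gx_1g^{-1}x_2\,gx_3g^{-1}\cdots gx_{4n-1}g^{-1},$$
where the $x_i$ are independent, with law $\sigma_t$ or $\sigma_{2t}$.

Fix a nontrivial homomorphism $\chi:U(1)\to G$. By invariance of Haar measure, it suffices to put $g=g_0\chi(z)$ and bound the average over $z$, for each fixed $g_0$.

In an orthonormal basis of $\mathfrak g_{\mathbb C}$, the matrix $D(z)=\operatorname{Ad}\chi(z)$ is diagonal with entries $z^j$, $|j|\le a$. Both exponents $\pm a$ occur, on basis vectors $e_\pm$, and $a\ge1$. Up to conjugation by $g_0$, the matrix $\operatorname{Ad}(w'^{-1}w)$ equals
$$W(z)=D(z)U_1D(z)^{-1}U_2\cdots U_{4n-1}D(z)^{-1}.$$
Here $U_i$ is $\operatorname{Ad}x_i$ or $\operatorname{Ad}(g_0^{-1}x_ig_0)$. These are independent orthogonal matrices, each satisfying the assumed hyperplane bound.

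Evaluate at the real point $R=e^{4\ell/a}$, and apply the factors in turn to a fixed unit vector $v$. For every vector $y$,
$$|D(R)^{\pm1}y|\ge\max\bigl(e^{4\ell}|\langle y,e_\pm\rangle|,\ e^{-4\ell}|y|\bigr).$$
The real or the imaginary part of $U\mapsto\langle Uy,e_\pm\rangle$ is a form on $E$ of norm at least $|y|/2$. So, conditionally on the previous steps, each step $D(R)^{\pm1}U_i$ expands the current vector by at least $e^{2\ell}$, except with probability at most $e^{-m}$.

The probability of $n$ or more exceptions is at most $2^{4n}e^{-mn}$. Outside this event,
$$|W(R)v|\ge e^{6\ell n-4\ell n}\ge2.$$
For a suitable unit vector $v'$, the polynomial
$$F(z)=z^{4an}\langle W(z)v-v,v'\rangle$$
then has degree at most $8an$ and satisfies $|F(R)|\ge1$.

Outside a subset of the unit circle of measure $Cne^{-mn}$, the point $z$ is at distance at least $e^{-mn}$ from every root $z_i$ of $F$. For such $z$ we have $|R-z_i|\le3Re^{mn}|z-z_i|$. Therefore
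$$C|w'^{-1}w|\ge|F(z)|\ge(3Re^{mn})^{-8an}.$$
This gives $|w'^{-1}w|>2\delta$, if the constant in the definition of $\delta$ is large. The total exceptional probability is at most $(2^{4n}+Cn)e^{-mn}\le e^{-mn/2}$. ∎

**Proof of Theorem 3.** Here implied constants may depend on the tuple. We show by induction on $j\ge1$ that almost every $(j+2)$-tuple satisfies
$$p\bigl(\mu_{O(m)},\,e^{-O(m^{1+1/j})}\bigr)\le e^{-m}\quad\text{for all large }m.\tag{8.2}$$

Let $\sigma$ be the measure attached to the first $j+1$ elements. They almost surely generate a dense subgroup, by the argument in the Example. For all large $n$, the hypothesis of Lemma 8.1 holds with
$$m=m_1n^{j-1},\qquad t=O(n^{j-1}),\qquad \ell=O(n^j).$$
For $j=1$ this follows from (5.3), applied to the triple $(t_0,\ell_0,m_0)$. For $j>1$ it follows from the induction hypothesis and $(*)$.

By Markov's inequality and the Borel–Cantelli lemma, almost every $g=g_{j+2}$ satisfies
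$$p\bigl(\eta_g,e^{-O(n^{j+1})}\bigr)\le e^{-m_1n^j/8}\quad\text{for all large }n.$$
The measures $\sigma$ and $g\sigma g^{-1}$ are finitely supported in $\Gamma$. So Lemma 7.1 gives
$$p\bigl(\mu_{O(n^j)},\,e^{-O(n^{j+1})}\bigr)\le Ce^{-m_1n^j/24}.$$
Taking $n$ to be a large multiple of $m^{1/j}$ proves (8.2).

For $k=j+2$, condition (0.2) therefore holds with $M=O((\log r)^{1/(k-2)})$. Since $k-2\ge k/3$, Theorem 4 gives the result after $A$ is tripled. ∎
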